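\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\Sd}{\dot{\mathsf{S}}}
\newcommand{\Ns}{\mathsf{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}

\begin{document}
\title[Uniqueness for wave maps in low dimensions]{Unconditional uniqueness for wave maps in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that wave maps are unique in the scale-invariant class $\partial u\in C([0,T);\dot H^{d/2-1})$ when $d\geq 3$ and the target is compact, and when $d=2$ and the target is a compact symmetric space, for instance a sphere. In the second case, every weak solution obeying the energy inequality equals the strong solution for as long as the latter exists. We compare a mollified weak solution with the smooth solutions issued from each of its time slices. For $d=2$ this requires an endpoint bound for the linearized equation, which we obtain from a parametrix built out of Killing fields.
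\end{abstract}
\maketitle

\section{Introduction}
Let $N$ be a smooth compact connected Riemannian manifold without boundary, isometrically embedded in $\R^n$. We write $\pi(p)$ for the orthogonal projection onto $T_pN$ and $\Pi$ for the nearest point projection onto $N$. On $\R\times\R^d$, Greek indices are raised with the metric $\mathrm{diag}(-1,1,\dots,1)$, and $\Box=\partial^\alpha\partial_\alpha$. We put $\partial u=(\partial_tu,\nabla u)$ and $u[t]=(u(t),\partial_tu(t))$. The Cauchy problem for wave maps into $N$ is
\begin{equation}\label{wm}
\Box u+\Gamma(u)(\partial^\alpha u,\partial_\alpha u)=0,\qquad u[0]=(u_0,u_1),
\end{equation}
where $\Gamma(e,e')=-(\partial_{\pi e}\pi)\pi e'$ is the second fundamental form.

A \emph{weak solution} on $[0,T)$ is an $N$-valued map with $\partial u\in L^\infty_{loc}([0,T);\dot H^{d/2-1})$ which solves the equation in distributions. By the equation, $\partial u$ is weakly continuous in time, so $u[t]$ is defined for every $t$. For $d=2$ these are the usual finite energy weak solutions.

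\subsection{Statement of the results}
Masmoudi and Planchon \cite{MP} proved that for $d\geq4$ the condition $\partial u\in C(\dot H^{d/2-1})$ determines the solution, with no auxiliary space-time bound. They suggested that for $d=3$ the same should hold with slightly more than the critical regularity, and they raised the problem of identifying weak and strong solutions for $d=2$. We treat both dimensions at the critical regularity.

\begin{theorem}\label{main}
Suppose that $d\geq3$, or that $d=2$ and $N$ is a Riemannian symmetric space. Then \eqref{wm} has at most one weak solution with
$$\partial u\in C([0,T);\dot H^{\frac d2-1}).$$
More generally, there is $\e_0=\e_0(N,d)>0$ such that \eqref{wm} has at most one weak solution with
\begin{equation}\label{jump}
\limsup_{t\downarrow t_0}\|\partial u(t)-\partial u(t_0)\|_{\dot H^{d/2-1}}\leq\e_0\quad\text{for all }t_0\in[0,T).
\end{equation}
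\end{theorem}

The targets allowed for $d=2$ include spheres, projective spaces, Grassmannians and compact Lie groups with a bi-invariant metric. In this dimension continuity can be replaced by the energy inequality.

\begin{theorem}\label{ws}
Let $d=2$ and let $N$ be a symmetric space. Let $u,u'$ be weak solutions on $[0,T)$ with the same data. Assume that $\|\partial u'(t)\|_{L^2}$ is constant and that $\|\partial u(t)\|_{L^2}\leq\|\partial u(0)\|_{L^2}$ for almost every $t$. Then $u=u'$.
\end{theorem}

Hence, for these targets and arbitrary finite energy data, the global weak solutions of \cite{Sh,Fr,MS} agree with the strong solution of \cite{Ta,ST1} on its whole interval of existence. By \cite{ST2}, this interval is $[0,\infty)$ if the energy is below that of every nonconstant harmonic sphere in $N$.

For a general target and $d=2$ we do not reach the energy class, but any gain of integrability is enough.

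\begin{theorem}\label{gen}
Let $d=2$ and $q>2$, and let $N$ be arbitrary. Then \eqref{wm} has at most one weak solution with $\partial u\in C([0,T);L^2)\cap L^2_{loc}([0,T);L^q_{loc})$.
\end{theorem}

\begin{remark}
Condition \eqref{jump} cannot be dropped for $d=2$ and $N=\mathbb S^2$. The solutions of \cite{KST} concentrate energy as $t\downarrow0$. They are weak solutions on some interval $[0,T)$, and they differ from the strong solution with the same data at $t=0$.
\end{remark}

The closest earlier result is \cite{MP}, which builds on \cite{SS,NSU} and also allows noncompact targets of bounded geometry; we do not consider those. Finite energy weak solutions are unique for $d=1$ \cite{Zh} and are not unique for $d=3$ \cite{Wi}. Struwe \cite{St} proved that a weak solution with the energy inequality coincides with a \emph{smooth} solution having the same data. Uniqueness for finite energy data and $d=2$, with or without the energy inequality, is recorded as open in \cite{GMS}. For recent results of the same kind on Schr\"odinger equations, see \cite{CHS,LZ}.

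The proof in \cite{MP} estimates the difference of two solutions with the endpoint Strichartz inequality, which is unavailable for $d\leq 3$. We apply dispersive estimates to smooth solutions only. A mollified weak solution solves \eqref{wm} up to an error, and this error is transported by the equation linearized around exact smooth solutions. This is the principle of Bressan's error formula for conservation laws \cite[Lemma 6.1]{Br}. For $d\geq3$ the linear bound we need is dual to Tataru's weak stability estimate \cite{Ta}. For $d=2$ the error is controlled only in $L^1$, and that estimate is not sufficient. The main work is Proposition \ref{jacobi}: for symmetric targets, the linearized flow loses only the square root of a logarithm on such errors. Noether's conservation laws then give just enough decay to compensate.

\section{Smooth solutions and reduction to small data}
We call data \emph{classical} if they are smooth and equal to $(p,0)$ outside a compact set, for some $p\in N$. We use the same word for the smooth solutions they generate. We need the following parts of the main theorem of \cite{Ta}.

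\begin{theorem}[Tataru]\label{tataru}
Let $d\geq2$. There is $s_0\in[\frac{d-1}2,\frac d2)$ with the following property. Fix $s\in(s_0,\frac d2)$. Classical data $V[\tau]$ with $\|\partial V(\tau)\|_{\dot H^{d/2-1}}$ small enough generate a global smooth solution, and
$$\sup_t\|\partial V(t)\|_{\dot H^{d/2-1}}\lesssim\|\partial V(\tau)\|_{\dot H^{d/2-1}}.$$
Two such solutions with the same $p$ satisfy
\begin{equation}\label{stab}
\sup_t\|V(t)-V'(t)\|_{\dot H^s}\lesssim\|V[\tau]-V'[\tau]\|_{\dot H^s\times\dot H^{s-1}}.
\end{equation}
\end{theorem}

Our three theorems follow from one local statement. We write $B_r=B(0,r)\subset\R^d$.

\begin{proposition}\label{local}
Let $u,u':[0,2]\times B_6\to N$ solve the wave map equation in distributions, with $u[0]=u'[0]$ and
\begin{equation}\label{small}
\sup_t\big(\|\partial u(t)\|_{H^{d/2-1}(B_6)}+\|\partial u'(t)\|_{H^{d/2-1}(B_6)}\big)\leq\e.
\end{equation}
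Assume one of the following:
\begin{itemize}
\item[(A)] $\partial u,\partial u'\in L^2(0,2;L^q(B_6))$ for some $2<q<\infty$;
\item[(B)] $d=2$ and $N$ is symmetric.
\end{itemize}
If $\e$ is small, depending on $N$, $d$ and in case {\rm(A)} on $q$, then $u=u'$ on $[0,1]\times B_1$.
\end{proposition}

For $d\geq3$, (A) holds with $q=d$ by Sobolev embedding.

\begin{proof}[Proof of Theorems \ref{main}--\ref{gen}]
Let $t_0$ be the supremum of the times up to which two solutions $u,u'$ agree, and suppose $t_0<T$. By weak continuity, $u[t_0]=u'[t_0]$.

Both solutions satisfy the inequality in \eqref{jump} at $t_0$. This needs proof only for Theorem \ref{ws}. There, by weak continuity, the energy inequality holds for all $t$, so
$$\|\partial u(t)\|_{L^2}\leq\|\partial u'(t_0)\|_{L^2}=\|\partial u(t_0)\|_{L^2}.$$
Hence $\partial u$, like $\partial u'$, is strongly continuous at $t_0$.

Write $\partial u(t_0)=g+g'$ with $g\in C_c^\infty$ and $\|g'\|_{\dot H^{d/2-1}}\leq\e_0$. Consider $u(t_0+rt,x_0+rx)$ and the same rescaling of $u'$. The norm of $\partial u$ in $\dot H^{d/2-1}$ is scale invariant and controls its norm in $H^{d/2-1}(B_6)$. So for small $r$, independent of $x_0$, the rescaled maps satisfy \eqref{small} with $\e=C\e_0+C_gr$. If $\e_0$ and $r$ are small, Proposition \ref{local} gives $u=u'$ on $[t_0,t_0+r]\times\R^d$, a contradiction.
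\end{proof}

\section{Proof of Proposition \ref{local}}
\subsection{The error formula}
Let $\rho\geq0$ be smooth, even, of integral one and compactly supported in the open unit ball of $\R^{1+d}$. Put $\rho_\eta=\eta^{-1-d}\rho(\cdot/\eta)$ and
$$u_\eta(t,x)=(\rho_\eta*u)(t+\eta,x).$$
The following lemma is proved in Appendix \ref{appB}.

\begin{lemma}\label{ext}
There is $p\in N$ such that, for small $\eta$, there is a smooth map $U_\eta:[0,1]\times\R^d\to N$ with
$$U_\eta=\Pi(u_\eta)\text{ on }B_3,\qquad U_\eta=p\text{ outside }B_5,\qquad\|\partial U_\eta(t)\|_{\dot H^{d/2-1}}\lesssim\e.$$
The same holds for $u'$, with a map $U'_\eta$ and the same $p$. Moreover $U_\eta[0]-U'_\eta[0]\to0$ in $\dot H^s\times\dot H^{s-1}$ as $\eta\to0$, for $s_0<s<d/2$.
\end{lemma}

The tension of $U_\eta$ is the tangent vector field
$$f_\eta=\Box U_\eta+\Gamma(U_\eta)(\partial^\alpha U_\eta,\partial_\alpha U_\eta)=\pi(U_\eta)\Box U_\eta.$$

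Along a smooth wave map $V$, let $D_\alpha=\pi(V)\partial_\alpha$ and let $R$ be the curvature tensor. The linearized operator on sections of $V^*TN$ is
$$Lw=D^\alpha D_\alpha w+R(w,\partial^\alpha V)\partial_\alpha V.$$
Solutions of $Lw=0$ are called Jacobi fields. If $w$ has compact support in space, Green's formula gives
\begin{equation}\label{green}
\int_a^b\!\!\int(w\cdot Lz-Lw\cdot z)\,dx\,dt=\Big[\int(D_tw\cdot z-w\cdot D_tz)\,dx\Big]_a^b.
\end{equation}

For $\tau\in[0,1]$ let $V_\eta^\tau$ be the classical solution with $V^\tau_\eta[\tau]=U_\eta[\tau]$. It is global by Theorem \ref{tataru}, and it depends smoothly on $\tau$ by the classical local theory. Thus $\partial_\tau V^\tau_\eta$ is a Jacobi field. Differentiating $V^\tau_\eta[\tau]=U_\eta[\tau]$ in $\tau$ shows that its data at time $\tau$ are
$$\big(0,\ \partial_t^2U_\eta(\tau)-\partial_t^2V^\tau_\eta(\tau)\big)=(0,-f_\eta(\tau)).$$
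Fix $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. Let $w^\tau_\eta$ be the Jacobi field along $V_\eta^\tau$ with $w^\tau_\eta[\tau]=(0,-\chi f_\eta(\tau))$. By finite speed of propagation it equals $\partial_\tau V^\tau_\eta$ on $[\tau,1]\times B_1$. Since $V^t_\eta(t)=U_\eta(t)$, we obtain
\begin{equation}\label{fan}
U_\eta(t)-V^0_\eta(t)=\int_0^tw^\tau_\eta(t)\,d\tau\quad\text{on }B_1,\qquad 0\leq t\leq1.
\end{equation}

On $B_1$ we have $U_\eta(t)\to u(t)$ and $U'_\eta(t)\to u'(t)$ in $L^2$. By Lemma \ref{ext} and \eqref{stab}, the difference of the classical solutions with data $U_\eta[0]$ and $U'_\eta[0]$ tends to zero. It therefore suffices to show that \emph{the right side of \eqref{fan} tends to zero in distributions along some sequence $\eta\to0$, the same for $u$ and $u'$.}

\subsection{Case (A)}
\begin{lemma}\label{dual}
Let $2<q<\infty$, and let $V$ be a classical solution with $\|\partial V\|_{L^\infty\dot H^{d/2-1}}$ small. Let $w$ be a smooth Jacobi field with $w[\tau]=(0,g)$ and $g$ supported in $B_3$. For $\varphi\in C_c^\infty(\R^d;\R^n)$,
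$$\Big|\int w(t)\cdot\varphi\,dx\Big|\leq C_\varphi\|g\|_{L^{q/2}},$$
where $C_\varphi$ does not depend on $V$, $t$ or $\tau$.
\end{lemma}

\begin{proof}
Choose $s\in(s_0,d/2)$ with $\frac{2d}{d-2s}\geq\frac q{q-2}$. Consider the solutions with data $(V(t),\partial_tV(t)+\lambda\pi(V(t))\varphi)$ at time $t$, and let $z$ be their derivative at $\lambda=0$. By \eqref{stab},
$$\|z(\tau)\|_{\dot H^s}\lesssim\|\pi(V(t))\varphi\|_{\dot H^{s-1}}\leq C_\varphi.$$
Here we used that $\pi(V(t))\varphi$ has fixed compact support and is bounded in $H^{d/2}$, and that $|s-1|<d/2$. By \eqref{green}, $\int w(t)\cdot\varphi=-\int g\cdot z(\tau)$. We conclude by the inequalities of H\"older and Sobolev.
\end{proof}

Under (A) we have $\partial u_\eta\to\partial u$ in $L^2L^q$ and $\Box u_\eta\to\Box u$ in $L^1L^{q/2}$ on $(0,1)\times B_3$. Also $u_\eta\to u$ boundedly and in measure. Hence
$$f_\eta=\pi(U_\eta)\big(d\Pi(u_\eta)\Box u_\eta+d^2\Pi(u_\eta)(\partial^\alpha u_\eta,\partial_\alpha u_\eta)\big)$$
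converges in $L^1L^{q/2}$ to the same expression formed with $u$. That expression is zero, because $\Box u$ and $d^2\Pi(u)(\partial^\alpha u,\partial_\alpha u)$ are normal to $N$. Lemma \ref{dual} now shows that the right side of \eqref{fan} tends to zero. This settles case (A).

\subsection{Case (B)}
From now on $d=2$ and $N$ is symmetric. The substitute for Lemma \ref{dual} is the following estimate, proved in Section \ref{secjac}.

\begin{proposition}\label{jacobi}
Let $V$ be a classical solution with $\|\partial V\|_{L^\infty L^2}$ small, and let $0\leq\tau<1$. Let $w$ be a smooth Jacobi field with $w[\tau]=(0,g)$ and $g$ compactly supported. For every integer $\ell\geq1$,
$$\|w\|_{L^\infty(\tau,1;L^2)}\leq C(N)\big(\sqrt\ell\,\|g\|_{L^1}+2^{-\ell}\|g\|_{L^2}\big).$$
\end{proposition}

To absorb the factor $\sqrt\ell$ we need a rate for $f_\eta$. It comes from the conservation laws used in \cite{Sh,He,Fr}, through a commutator estimate in the spirit of \cite{CET}.

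\begin{lemma}\label{rate}
We have $\|f_\eta\|_{L^1((0,1)\times B_3)}\lesssim\omega(\eta)$, where $\int_0^1\omega(\eta)^2\frac{d\eta}\eta<\infty$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $u$. Let $X$ be a Killing field of $N$. Test the equation against $\varphi X(u)\in H^1\cap L^\infty$, with $\varphi\in C_c^\infty$. Since $\nabla X$ is antisymmetric, we get
\begin{equation}\label{noether}
\partial^\alpha(X(u)\cdot\partial_\alpha u)=0\quad\text{on }(0,2)\times B_6.
\end{equation}
In the same way, $\partial^\alpha(X(U_\eta)\cdot\partial_\alpha U_\eta)=X(U_\eta)\cdot f_\eta$. Finitely many Killing fields span every tangent space, so it is enough to estimate $X(U_\eta)\cdot f_\eta$.

Extend $u$ to a compactly supported element of $H^1\cap L^\infty(\R^3;\R^n)$ and set
$$\omega(\eta)=\big\|\min\big(\eta|\zeta|,(\eta|\zeta|)^{-1}\big)|\zeta|\,\hat u(\zeta)\big\|_{L^2(\R^3)}.$$
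Then $\int_0^\infty\omega^2\,d\eta/\eta\lesssim\|\partial u\|^2_{L^2}$. We undo the time shift, so that $u_\eta=\rho_\eta*u$, and work at points $Z\in(\eta,1+\eta)\times B_3$.

Let $b\in C_c^\infty(\R^n;\R^n)$ equal $(d\Pi)^T(X\circ\Pi)$ near $N$. Then $b(u)=X(u)$ in \eqref{noether}, and $X(U_\eta)\cdot\partial_\alpha U_\eta=b(u_\eta)\cdot\partial_\alpha u_\eta$. Subtracting the mollification of \eqref{noether} gives
\begin{multline}\label{comm}
X(U_\eta)\cdot f_\eta=b'(u_\eta)\partial^\alpha u_\eta\cdot\partial_\alpha u_\eta\\
-\int\partial^\alpha\rho_\eta(h)\big[b(u(Z-h))-b(u_\eta(Z))\big]\cdot\partial_\alpha u(Z-h)\,dh.
\end{multline}
For $|h|\leq\eta$ let $r_h=u(\cdot-h)-u_\eta+h^\beta\partial_\beta u_\eta$. This function is uniformly bounded. Since $\rho$ is even, $|\hat r_h|\lesssim\min(\eta^2|\zeta|^2,1)|\hat u|$, so $\|r_h\|_{L^2}\lesssim\eta\,\omega(\eta)$. By Taylor's formula the bracket in \eqref{comm} equals
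$$-h^\beta b'(u_\eta)\partial_\beta u_\eta+O(|r_h|+\eta^2|\partial u_\eta|^2).$$
The Gagliardo--Nirenberg inequality gives
$$\eta\|\partial u_\eta\|_{L^4}^2\lesssim\eta\|u\|_{L^\infty}\|\partial^2u_\eta\|_{L^2}\lesssim\omega(\eta).$$
As $\|\partial\rho_\eta\|_{L^1}\lesssim\eta^{-1}$, the remainder contributes $O(\omega(\eta))$ to \eqref{comm} in $L^1$. The other terms add up to
$$b'(u_\eta)\partial_\beta u_\eta\cdot\big(\partial^\alpha(h^\beta\rho_\eta)*\partial_\alpha u\big).$$
The kernel here is an $L^1$-normalized dilate of a test function with mean zero. So the convolution is $O(\omega(\eta))$ in $L^2$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

On $B_3$ we also have $|f_\eta|\lesssim\eta^{-2}$. Apply Proposition \ref{jacobi} with $\ell=\lceil3\log_2(1/\eta)\rceil$. The $L^2$ norm of the right side of \eqref{fan} is then at most
$$C\big(\omega(\eta)\sqrt{\log(1/\eta)}+\eta\big).$$
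We may replace $\omega$ by the sum of the functions attached to $u$ and to $u'$. Since $\int_0^{1/2}\frac{d\eta}{\eta\log(1/\eta)}=\infty$, we have $\liminf_{\eta\to0}\omega(\eta)^2\log(1/\eta)=0$. This settles case (B).

\section{Proof of Proposition \ref{jacobi}}\label{secjac}
We argue by duality and construct approximate solutions of $Lz=F$ at the regularity $H^1$. The obstacle is the action of the low frequencies of $z$ on the high frequencies of $V$. We remove it by letting each dyadic piece of $z$ move $V$ by an infinitesimal isometry. The special role of symmetric targets in difference estimates is visible, in gauge variables, in \cite{NSU,Tao5} and in the model case of \cite{MP}.

\subsection{Function spaces}
We work on $[\tau,1]\times\R^2$ and write $\langle\cdot,\cdot\rangle$ for the space-time pairing. Let $P_k$ and $P_{<k}$ be the spatial Littlewood--Paley operators, $P_{\geq k}=1-P_{<k}$ and $\phi_k=P_k\phi$. A superscript $k$ is only a label. Put $Q(\phi,\psi)=\partial^\alpha\phi\,\partial_\alpha\psi$.

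We use the spaces $\Ss$ and $\Ns$ of Tataru and Tao, in the version of \cite{ST1}. They are invariant under spatial translations, and
$$\|\phi\|_\Ss^2=\|\phi\|_{L^\infty}^2+\|\phi\|_{\Sd}^2,\qquad\|\phi\|_{\Sd}^2\sim\sum_k\|\phi_k\|_\Ss^2,\qquad\|F\|^2_\Ns\sim\sum_k\|F_k\|_\Ns^2.$$
The space $\Ss$ is an algebra, $L^1L^2\subset\Ns$, and for some $\delta\in(0,1)$,
\begin{align}
\|\partial\phi_k\|_{L^\infty L^2}\lesssim\|\phi_k\|_\Ss&\lesssim\|\Box\phi_k\|_\Ns+\|\partial\phi_k(1)\|_{L^2},\label{en}\\
\|P_j(\Phi\phi_k)\|_\Ss&\lesssim2^{-\delta(k-j)_+}\|\Phi\|_\Ss\|\phi_k\|_\Ss,\label{SS}\\
\|P_j(\Phi F_k)\|_\Ns&\lesssim2^{-\delta(k-j)_+}\|\Phi\|_\Ss\|F_k\|_\Ns.\label{SN}
\end{align}
For $i\leq i'$ one has the null form estimates
\begin{align}
\|P_jQ(\phi_i,\psi_{i'})\|_\Ns&\lesssim2^{-\delta|i'-j|}\|\phi_i\|_\Ss\|\psi_{i'}\|_\Ss,\label{bi}\\
\|P_j(\Phi_lQ(\phi_i,\psi_{i'}))\|_\Ns&\lesssim2^{-\delta|\max(l,i')-j|-\delta(l-i)_+}\|\Phi_l\|_\Ss\|\phi_i\|_\Ss\|\psi_{i'}\|_\Ss.\label{tri}
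\end{align}
See \cite[Theorem 3]{Tao} and \cite[Proposition 2.3]{ST1}. We take \eqref{SN} in the form given in \cite{Tao}, with no gain for $j>k$.

Let $\|\partial V\|_{L^\infty L^2}\leq\e$. We quote three facts about $V$. First, $\|V\|_{\Sd}\lesssim\e$ by \cite{Ta}; see \cite[Theorem 1.1]{ST1}. Set
$$\sigma=\delta/8,\qquad c_k=\sum_l2^{-\sigma|k-l|/2}\|V_l\|_\Ss,$$
so that $\|c\|_{\ell^2}\lesssim\e$ and $c_l\leq2^{\sigma|k-l|/2}c_k$.

Second, by the Moser estimates in \cite[Proposition 2.3]{ST1}, for a fixed smooth function $\Theta$ and uniformly in $k$,
\begin{equation}\label{moser}
\|\Theta(P_{<k}V,V)\|_\Ss\lesssim1,\qquad\|P_l\Theta(P_{<k}V,V)\|_\Ss\lesssim c_l.
\end{equation}

Third, let $(e_\mu)$ be the standard basis of $\R^n$ and consider the antisymmetric matrices
$$\A_\mu=\Gamma(e_\mu,\cdot)-\Gamma(e_\mu,\cdot)^T=[\pi,\partial_{\pi e_\mu}\pi].$$
For a large constant $m$ put
$$W^k=P_{<k-m}V,\qquad a_\mu^k=P_{<k-m}\A_\mu(V),\qquad\mathcal B^k\psi=a^k_\mu\,Q(W^{k,\mu},\psi).$$
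The gauge covariant estimate \cite[Proposition 3.2]{ST1} gives
\begin{equation}\label{para}
\|\psi_k\|_\Ss\lesssim\|(\Box+2\mathcal B^k)\psi_k\|_\Ns+\|\partial\psi_k(1)\|_{L^2}.
\end{equation}
For a wave map, the norms in the hypothesis of that proposition are controlled by the $\Ss$ norm \cite[Section 3]{ST1}. So $m$ and the constant in \eqref{para} can be fixed independently of $V$ and $\e$.

We shall use two more quantities. For $\Psi\in L^\infty L^2$ and $G\in L^1L^2$ let
$$\|\Psi\|_\sigma=\sup_l2^{-\sigma l}\|\Psi_l\|_\Ss,\qquad[G]_k=\sup_j\ \sup_{\|\Phi\|_\Ss\leq1}2^{\sigma|j-k|}\|P_j(\Phi G)\|_\Ns.$$
By \eqref{SS} and the algebra property,
\begin{equation}\label{module}
\|\Phi\Psi\|_\sigma\lesssim\|\Phi\|_\Ss\|\Psi\|_\sigma,\qquad[\Phi G]_k\lesssim\|\Phi\|_\Ss[G]_k,\qquad\|G\|_\Ns\lesssim[G]_k.
\end{equation}
If $\Theta(p,p)=0$ for all $p\in N$, then $\Theta(W^k,V)=\tilde\Theta(W^k,V)P_{\geq k-m}V$ with $\tilde\Theta$ smooth. So \eqref{moser} and \eqref{module} give
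\begin{equation}\label{vanish}
\|\Theta(W^k,V)\|_\sigma\lesssim2^{-\sigma k}c_k.
\end{equation}

\subsection{Killing fields}
Let $(X_a)$ be a basis of the Killing fields of $N$. Since $N$ is symmetric, for $p\in N$ and $y\in\R^n$ there is a Killing field $X$ with $X(p)=\pi(p)y$ and $\nabla X(p)=0$, namely an infinitesimal transvection. On the unit sphere it is $X(p')=(p\cdot p')y-(y\cdot p')p$.

Write $X=(\theta^a(p)y)X_a$, where the $\theta^a(p)$ are row vectors. They are unique and smooth in $p$, because the linear map $X\mapsto(X(p),\nabla X(p))$ is injective and depends smoothly on $p$. Put $Y_{a\mu}=\nabla_{\pi e_\mu}X_a$. We extend functions on $N$ to $\R^n$ by composing with $\Pi$ and cutting off away from $N$. On $N$ we have
\begin{equation}\label{ident}
X_a\theta^a=\pi,\qquad Y_{a\mu}\theta^a=0,\qquad X_a\,\partial_\mu\theta^a=\pi\A_\mu.
\end{equation}
The first two identities are the definition of $\theta^a$. For the third, differentiate the first along $\pi e_\mu$, apply $\pi$, and use the second together with $\pi(\partial\pi)\pi=0$.

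Define
$$K^k=X_a(V)\theta^a(W^k),\qquad\Psi^k=K^k-\pi(V),\qquad\T F=\sum_k\Psi^kP_kF.$$
By \eqref{moser}, \eqref{vanish} and \eqref{ident},
\begin{equation}\label{psi}
\|\Psi^k\|_\Ss\lesssim1,\qquad\|P_l\Psi^k\|_\Ss\lesssim\e\,2^{-\sigma(k-l)_+}.
\end{equation}
The following lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{inv}
For small $\e$, the operator $1+\T$ has a uniformly bounded inverse on $L^1L^2$. Put $\|G\|_*=\|(1+\T)^{-1}G\|_\Ns$. Then
\begin{align}
\|G\|_*&\lesssim[G]_k\quad\text{for every }k,\label{star1}\\
\|\Psi Q(\phi_i,\psi)\|_*&\lesssim2^{\sigma i}\|\Psi\|_\sigma\|\phi_i\|_\Ss\|\psi\|_{\Sd}.\label{star2}
\end{align}
\end{lemma}

\subsection{The parametrix}
Given $F\in L^1L^2$, let $y$ solve
\begin{equation}\label{y}
\Box y+2\sum_k\mathcal B^ky_k=F,\qquad y[1]=0.
\end{equation}
Since $V$ is classical, the coefficients of the $\mathcal B^k$ are bounded uniformly in $k$. By almost orthogonality, the sum is an $L^2$-bounded operator applied to $\partial y$. So there is a solution $y\in C(H^1)\cap C^1(L^2)$ with $\Box y\in L^1L^2$, and $\|y\|_{\Sd}<\infty$ by \eqref{en}. Put
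$$z^k=K^ky_k,\qquad E^k=Lz^k-K^kF_k.$$
Each $z^k$ is a section of $V^*TN$.

\begin{lemma}\label{err}
We have $\|y\|_{\Sd}\lesssim\|F\|_\Ns$ and $\sum_k\|E^k\|_*\lesssim\e\|F\|_\Ns$.
\end{lemma}

\begin{proof}
Let $d_k=\sum_{|k'-k|\leq3}\|y_{k'}\|_\Ss$. Let $\kappa_k$ be the kernel of $P_k$, and let $T_h$ be translation by $h\in\R^2$. Applying $P_k$ to \eqref{y} gives
\begin{equation}\label{yk}
(\Box+2\mathcal B^k)y_k=F_k+H^k,
\end{equation}
where, omitting the index $\mu$,
\begin{multline*}
H^k=2\sum_{|k'-k|\leq3}\int\kappa_k(h)\Big\{(a^k-T_ha^{k'})\,Q(W^k,T_hy_{k'})\\
+(T_ha^{k'})\,Q(W^k-T_hW^{k'},T_hy_{k'})\Big\}\,dh.
\end{multline*}
The two differences have frequencies $2^l\ll2^k$, and by \eqref{moser}
$$\|P_l(a^k-T_ha^{k'})\|_\Ss+\|P_l(W^k-T_hW^{k'})\|_\Ss\lesssim(1+2^k|h|)\,2^{l-k}c_l.$$
Use \eqref{Ta} from Appendix \ref{appA} for the first term in braces and \eqref{Tb} for the second. With \eqref{module}, this gives
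\begin{equation}\label{H}
[H^k]_k\lesssim c_kd_k.
\end{equation}
Now \eqref{para} yields $\|y_k\|_\Ss\lesssim\|F_k\|_\Ns+\e d_k$. Summing the squares proves the first claim.

Isometries of $N$ map wave maps to wave maps, so $L(X_a(V))=0$. Hence, for scalar functions $\xi^a$,
$$L(\xi^aX_a(V))=(\Box\xi^a)X_a(V)+2Y_{a\mu}(V)\,Q(\xi^a,V^\mu).$$
Take $\xi^a=\theta^a(W)y_k$ with $W=W^k$, and use \eqref{yk}. We find $E^k=K^kH^k+E_1+E_2+E_3$, where
\begin{align*}
E_1={}&2\big(X_a(V)\partial_\mu\theta^a(W)-K^ka^k_\mu\big)Q(W^\mu,y_k)+2Y_{a\mu}(V)\theta^a(W)\,Q(V^\mu,y_k),\\
E_2={}&X_a(V)\big(\partial_\mu\partial_\nu\theta^a(W)y_k\big)Q(W^\nu,W^\mu)+2Y_{a\mu}(V)\big(\partial_\nu\theta^a(W)y_k\big)Q(W^\nu,V^\mu),\\
E_3={}&X_a(V)\big(\partial_\mu\theta^a(W)y_k\big)\Box W^\mu.
\end{align*}
We show that each of the four terms is $O(c_kd_k)$ in the norm $\|\cdot\|_*$. The second claim then follows from the Cauchy--Schwarz inequality.
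\begin{itemize}
\item The term $K^kH^k$. Use \eqref{H}, \eqref{module} and \eqref{star1}.

\item The term $E_1$. Write $a^k_\mu=\A_\mu(V)-P_{\geq k-m}\A_\mu(V)$. By \eqref{ident}, the estimate \eqref{vanish} applies to
$$X_a(V)\partial_\mu\theta^a(W)-K^k\A_\mu(V)\quad\text{and}\quad Y_{a\mu}(V)\theta^a(W).$$
The same bound holds for $K^kP_{\geq k-m}\A_\mu(V)$, by \eqref{moser} and \eqref{module}. So both coefficients in $E_1$ have $\|\cdot\|_\sigma\lesssim2^{-\sigma k}c_k$. Apply \eqref{star2} with $\phi_i=y_k$.

\item The term $E_2$. It is a sum of terms $\Psi Q(W,\psi)$ with $\psi\in\{W,V\}$ and $\|\Psi\|_\sigma\lesssim2^{-\sigma k}d_k$. Decompose $W$ dyadically. Then \eqref{star2} gives the bound $\sum_{i\leq k}2^{\sigma(i-k)}c_id_k\lesssim c_kd_k$.

\item The term $E_3$. By the equation for $V$, it has the form
$$\Psi\sum_{i,i'}G^{i,i'},\qquad G^{i,i'}=P_{<k-m}\big(\Gamma(V)Q(V_i,V_{i'})\big),$$
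with $\|\Psi\|_\Ss+2^{\sigma k}\|\Psi\|_\sigma\lesssim d_k$. By symmetry we may assume $i\leq i'$.

For $i\leq k$, sum over $i'$ first and write $P_{<k-m}$ as an integral of translations against its kernel. Then \eqref{star2} gives $2^{\sigma(i-k)}c_id_k$, which sums as for $E_2$.

For $i>k$ and $\|\Phi\|_\Ss\leq1$ we have
$$\|P_j(\Phi G^{i,i'})\|_\Ns\lesssim c_ic_{i'}\min\big(2^{-3\sigma(i'-k)},\,2^{-3\sigma|j-i'|}\big).$$
For the first bound, estimate the dyadic pieces of $G^{i,i'}$ by \eqref{Tb} and then use \eqref{SN}. For the second, write $P_{<k-m}$ as an integral of translations and use \eqref{Tb} with the multiplier $\Phi\,T_h\Gamma(V)$. The geometric mean with weights $\frac23$ and $\frac13$ gives
$$[G^{i,i'}]_k\lesssim2^{-\sigma(i'-k)}c_ic_{i'}.$$
The sum over $k<i\leq i'$ is $O(c_k)$. We conclude by \eqref{module} and \eqref{star1}.\qedhere
\end{itemize}
\end{proof}

\subsection{End of the proof}
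Since $w$ is tangent to $N$ along $V$, we have $\langle w,(1+\T)F\rangle=\sum_k\langle w,K^kF_k\rangle$. Let $M$ be the best constant in
$$|\langle w,(1+\T)F\rangle|\leq M\|F\|_\Ns,\qquad F\in L^1L^2.$$
Equivalently, $|\langle w,G\rangle|\leq M\|G\|_*$ for all $G\in L^1L^2$.

We first check that $M$ is finite. The functions $(K^k)^Tw$ have a common compact support and are bounded in $C^2$ uniformly in $k$. So $\tilde w=\sum_kP_k((K^k)^Tw)$ satisfies $\tilde w,\partial\tilde w\in C(L^2)$. Let $\Box\psi=F$ with $\psi[1]=0$. One integration by parts and \eqref{en} give
$$|\langle w,(1+\T)F\rangle|=|\langle\tilde w,\Box\psi\rangle|\leq C_{\tilde w}\|\partial\psi\|_{L^\infty L^2}\lesssim C_{\tilde w}\|F\|_\Ns.$$

Now apply \eqref{green} to $w$ and $z^k$ on $[\tau,1]$. As $z^k[1]=0$,
$$\langle w,K^kF_k\rangle=-\int g\cdot z^k(\tau)\,dx-\langle w,E^k\rangle.$$
Put $\Lambda=\sqrt\ell\,\|g\|_{L^1}+2^{-\ell}\|g\|_{L^2}$. Since $|z^k|\lesssim|y_k|$, Bernstein's inequality gives
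\begin{align*}
\sum_k\Big|\int g\cdot z^k(\tau)\,dx\Big|&\lesssim\|g\|_{L^1}\sum_{k\leq\ell}2^k\|y_k(\tau)\|_{L^2}+\|g\|_{L^2}\sum_{k>\ell}\|y_k(\tau)\|_{L^2}\\
&\lesssim\Lambda\|y(\tau)\|_{H^1}.
\end{align*}
Because $y(1)=0$, we have $\|y(\tau)\|_{H^1}\lesssim\|\partial y\|_{L^\infty L^2}\lesssim\|F\|_\Ns$. By Lemma \ref{err}, $\sum_k|\langle w,E^k\rangle|\lesssim\e M\|F\|_\Ns$. Thus $M\leq C\Lambda+C\e M$, and $M\lesssim\Lambda$ for small $\e$.

Finally, $\|G\|_*\lesssim\|G\|_{L^1L^2}$ by Lemma \ref{inv}. So $|\langle w,G\rangle|\lesssim\Lambda\|G\|_{L^1L^2}$ for all $G$, which proves Proposition \ref{jacobi}.\qed

\appendix
\section{Multilinear estimates}\label{appA}
\begin{lemma}
For $i\leq i'$,
\begin{align}
\|P_j(\Psi Q(\phi_i,\psi_{i'}))\|_\Ns&\lesssim2^{-3\sigma|j-i'|}\,2^{\sigma i}\|\Psi\|_\sigma\|\phi_i\|_\Ss\|\psi_{i'}\|_\Ss,\label{Ta}\\
\|P_j(\Phi Q(\phi_i,\psi_{i'}))\|_\Ns&\lesssim2^{-3\sigma|j-i'|}\|\Phi\|_\Ss\|\phi_i\|_\Ss\|\psi_{i'}\|_\Ss.\label{Tb}
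\end{align}
\end{lemma}

\begin{proof}
We have $|j-i'|\leq|\max(l,i')-j|+(l-i)_+$. So \eqref{tri} reduces \eqref{Ta} to
$$\sum_l2^{\sigma l}\,2^{-(\delta-3\sigma)(l-i)_+}\lesssim2^{\sigma i},$$
which holds since $\delta=8\sigma$. In \eqref{Tb}, the part $P_{\geq i'}\Phi$ is covered by \eqref{Ta}. The part $P_{<i'}\Phi$ contributes only for $j\leq i'+O(1)$. There \eqref{SN} and \eqref{bi} give the factor
$$\sum_{l\leq i'+O(1)}2^{-\delta(l-j)_+}2^{-\delta|i'-l|}\lesssim(1+|i'-j|)\,2^{-\delta|i'-j|},$$
which is enough.
\end{proof}

\begin{proof}[Proof of Lemma \ref{inv}]
At each time, $\|\Psi^k\|_{L^2}\lesssim\|V-W^k\|_{L^2}\lesssim\e2^{-k}$ and $\|\nabla\Psi^k\|_{L^2}\lesssim\e$. Use Bernstein's inequality with the first bound for $j\leq k+10$, and with the second otherwise. This gives
$$\|P_j(\Psi^kF_k)\|_{L^2}\lesssim\e\,2^{-|j-k|}\|F_k\|_{L^2}.$$
So $\T$ has norm $O(\e)$ on $L^1L^2$, and $(1+\T)^{-1}=\sum_{r\geq0}(-\T)^r$. We claim that
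\begin{equation}\label{decay}
\|P_j(1+\T)^{-1}G\|_\Ns\lesssim2^{-\sigma|j-k|/6}[G]_k.
\end{equation}

Assume $[G]_k=1$, and set $k_{-1}=k$ and $k_r=j$. Then $P_j\T^rG$ is the sum over $k_0,\dots,k_{r-1}$ of the terms
$$J=P_{k_r}\Psi^{k_{r-1}}P_{k_{r-1}}\cdots\Psi^{k_0}P_{k_0}G,$$
and this sum converges absolutely in $L^1L^2$. We estimate $J$ in two ways.

In $P_{i'}(\Psi^iF_i)$, only the pieces $P_l\Psi^i$ with $l\leq i+10$ or $|l-i'|\leq10$ contribute. So \eqref{SN} and \eqref{psi} give
$$\|P_{i'}(\Psi^iF_i)\|_\Ns\lesssim\e\,2^{-\delta(i-i')_+}\|F_i\|_\Ns.$$
Iterating, we get
$$\|J\|_\Ns\leq C(C\e)^r2^{-\sigma D},\qquad D=\sum_{i=0}^r(k_{i-1}-k_i)_+.$$
Alternatively, write $P_{k_0},\dots,P_{k_{r-1}}$ as integrals of translations. Then $J$ is an integral, against a measure of mass at most $C^r$, of terms $P_j(\Phi\,T_hG)$. Here $\Phi$ is a product of $r$ translates of the $\Psi^{k_i}$, so $\|\Phi\|_\Ss\leq C^r$. Hence
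$$\|J\|_\Ns\leq C^{r+1}2^{-\sigma|j-k|}.$$

The total variation $\Delta=\sum_{i=0}^r|k_i-k_{i-1}|$ equals $2D+j-k$. The geometric mean of the two bounds, with weights $\frac23$ and $\frac13$, therefore gives
$$\|J\|_\Ns\leq C(C\e^{2/3})^r\,2^{-\sigma\Delta/3}\leq C(C\e^{2/3})^r\,2^{-\sigma|j-k|/6}\,2^{-\sigma\Delta/6}.$$
Summing over $k_0,\dots,k_{r-1}$ and then over $r$ proves \eqref{decay}.

By Young's inequality, \eqref{decay} implies $\|\sum_kG^k\|_*^2\lesssim\sum_k[G^k]_k^2$ for any series converging in $L^1L^2$. This contains \eqref{star1}. For \eqref{star2}, decompose $\psi$ dyadically and normalize $\|\Psi\|_\sigma=\|\phi_i\|_\Ss=1$. By \eqref{Ta} and \eqref{module},
$$[\Psi Q(\phi_i,\psi_{i'})]_{\max(i,i')}\lesssim2^{\sigma\min(i,i')}\|\psi_{i'}\|_\Ss.$$
Sum the terms with $i'\geq i$ in $\ell^2$ and those with $i'<i$ in $\ell^1$.
\end{proof}

\section{Localizing maps into $N$}\label{appB}
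We prove Lemma \ref{ext}. The idea, which goes back to Schoen and Uhlenbeck \cite{SU}, is that local averages of a map with small critical norm stay close to $N$.

By Poincar\'e's inequality there is $p\in N$, depending only on $u(0)$, with $\|u(0)-p\|_{L^2(B_6)}\lesssim\e$. Then \eqref{small} gives $\|u(t)-p\|_{H^{d/2}(B_6)}\lesssim\e$ for all $t$. We also have $\|\partial u(t)\|_{L^d(B_6)}\lesssim\e$. Poincar\'e's inequality on space-time balls of radius $\eta$ then shows that $\mathrm{dist}(u_\eta,N)\lesssim\e$ on $[0,1]\times B_{11/2}$.

Choose a smooth function $\varsigma:\R^d\to[0,\frac14]$ with $|\nabla\varsigma|\leq\frac12$, equal to $0$ on $B_3$ and to $\frac14$ outside $B_4$. Choose $\chi_1\in C_c^\infty(B_5)$ equal to $1$ on $B_4$. Set
$$\tilde u_\eta(t,x)=p+\frac{\chi_1(x)}{|B_1|}\int_{B_1}\big(u_\eta(t,x+\varsigma(x)h)-p\big)\,dh.$$
This function is smooth, equals $u_\eta$ on $B_3$, and equals $p$ outside $B_5$. On $B_4$ its values are averages of $u_\eta$ over balls, so they lie within $C\e$ of $N$ by Poincar\'e's inequality. Outside $B_4$ we have $|\tilde u_\eta-p|\lesssim\|u_\eta-p\|_{L^2(B_{11/2})}\lesssim\e$. We may therefore define $U_\eta=\Pi(\tilde u_\eta)$.

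The maps $x\mapsto x+\varsigma(x)h$, $|h|\leq1$, are uniformly smooth diffeomorphisms. Hence
$$\|\tilde u_\eta(t)-p\|_{H^{d/2}}+\|\partial_t\tilde u_\eta(t)\|_{H^{d/2-1}}\lesssim\e.$$
The same bound holds for $U_\eta$, by Moser's inequality and because $H^{d/2}\cap L^\infty$ acts on $H^{d/2-1}$ by multiplication.

It remains to compare the data. By weak continuity in time, $\tilde u_\eta[0]$ and $\tilde u'_\eta[0]$ have the same weak limit as $\eta\to0$, and their first components converge strongly in $L^2(B_5)$. Since $\partial_tU_\eta=d\Pi(\tilde u_\eta)\partial_t\tilde u_\eta$, it follows that $U_\eta[0]-U'_\eta[0]\to0$ in distributions. This difference is supported in $\overline{B_5}$ and bounded in $H^{d/2}\times H^{d/2-1}$. By Rellich's theorem it tends to zero in $H^s\times H^{s-1}$. As the support is fixed and $s-1>-d/2$, it also tends to zero in $\dot H^s\times\dot H^{s-1}$.\qed

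\end{document}
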